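# A power law for critical percolation on graphs of intermediate growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** There is an absolute constant $\delta>0$ such that critical bond and site percolation satisfy $\mathbb P_{p_c}(|K_v|\ge n)\le C_G\,n^{-\delta}$ on every unimodular quasi-transitive graph $G$ of volume growth at least $\exp((\log r)^3)$. This includes every unimodular quasi-transitive graph with return probabilities at most $\exp(-cn^\gamma)$, for any $\gamma>0$.

## 1. Introduction

Graphs are infinite, connected, simple and locally finite, and $K_v$ is the open cluster of $v$. Benjamini and Schramm [BS] conjectured that critical percolation on a quasi-transitive graph with $p_c<1$ has no infinite cluster. The best previous results known to me are as follows.

* Hermon and Hutchcroft [HH] treated bond percolation on unimodular quasi-transitive graphs with $p_n(v,v)\le e^{-cn^\gamma}$ for some $\gamma>1/2$. They proved the conjecture there, with the tail bound $C\exp(-\log^\beta n)$ for each $\beta<(2\gamma-1)/\gamma$. This bound decays more slowly than every power of $n$.
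* Hutchcroft proved the conjecture under exponential growth [H1]. For unimodular transitive graphs of exponential growth he obtained a power law, with exponent depending on the degree and the growth rate [H2].
* In September 2026, OpenAI proved the bond form of the conjecture for all quasi-transitive graphs [O1]. That theorem is qualitative. They also proved the sharp tail $n^{-1/2}$ for bond percolation on nonamenable quasi-transitive graphs [O2].
* On $\mathbb Z^d$, the bond and site conjectures were settled in 2026 through the reduction of Kozma and Nitzan [KN]; see [Go, BL].

**Theorem.** *There is an absolute constant $\delta>0$ with the following property. Let $G$ be a unimodular quasi-transitive graph such that*
$$|B(o,r)|\ge \exp\big((\log r)^3\big)\qquad\text{for all large } r. \tag{1}$$
*Then there is $C=C(G)$ such that, for both bond and site percolation,*
$$\mathbb P_p(|K_v|\ge n)\le C\,n^{-\delta}\qquad\text{for all } v\in V,\ n\ge1,\ p\le p_c .$$

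**Corollary.** *On these graphs, in both models, there is no infinite cluster at $p_c$, and $\mathbb P_p(|K_v|=\infty)\le C(p-p_c)^\delta$ for $p\ge p_c$.*

Since $p_{2n}(v,v)\ge c/|B(v,n)|$, a return probability bound with any $\gamma>0$ implies (1). Grigorchuk's gap conjecture predicts that every Cayley graph of superpolynomial growth satisfies (1). For bond percolation unimodularity can be dropped, since the nonunimodular case has tail of order $n^{-1/2}$ [H3].

To my knowledge, three things are new.

1. This is the first power-law upper bound valid on a general class of graphs of intermediate growth. It improves the rate in [HH] throughout their range, covers every $\gamma>0$, and strengthens the conclusion of [O1] on all graphs considered here.
2. The theorem covers site percolation, where the absence of an infinite critical cluster is itself new in this generality.
3. The exponent does not depend on the graph. This is new even for amenable graphs of exponential growth.

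The exponent obtained is very small, whereas the expected value is $1/2$. Polynomial growth is not covered.

**Method and credit.** The only percolation inputs are the Harris and BK inequalities and the finiteness of $\mathbb E_p|K_v|$ for $p<p_c$ [AV].

The event that a set meets two distinct large clusters is nearly increasing, and we prove an approximate Harris inequality for it. This lets us propagate uniqueness of large clusters along a chain of sets, at a cost given by the probability that the sets meet large clusters. To keep that cost low, a multiscale induction repeatedly builds new sets from independent finite clusters. Ranges of scales with almost no finite clusters need a separate argument.

The cluster-counting function in §3 comes from Aizenman, Kesten and Newman [AKN], and Lemma 2 is a variant of the two-ghost inequality [H2]. Using local connections to transfer two-cluster bounds is an idea of Cerf [C]. The bootstrap follows [HH, H4], and a multiscale use of two-ghost bounds appears in [EH]. Bisection and the weighting of queries by martingale increments appear in [O1], which inspired the proof of Lemma 7. See [Gl] for related three-point inequalities.

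## 2. Notation

Let $\Delta$ be the maximum degree and fix $p\in[1/(2\Delta),p_c)$. All clusters are almost surely finite. Constants $c,C$ may depend on $G$ but not on $p$. Constants implicit in $O(\cdot)$ are absolute.

Let $\Gamma=\operatorname{Aut}(G)$ and let $V_0$ be a set of orbit representatives. By unimodularity, Haar measure $d\gamma$ is invariant under both translations and under inversion. Write $|H|$ for the measure of $H\subseteq\Gamma$. If $x,y$ lie in the same orbit, then $\{\gamma:\gamma x=y\}$ has measure $|\Gamma_y|\in[c,C]$.

Choose $r_0$ so that every vertex is within distance $r_0$ of $\Gamma o$, and put $S=\{\gamma:d(o,\gamma o)\le 2r_0+1\}$. This set is compact and contains the identity. For $r\ge1$, the set $S^r$ contains every $\gamma$ with $d(o,\gamma o)\le r$. Hence $|S^r|\ge c|B(o,r)|$.

**The two models.** A *coordinate* is an edge in the bond model and a vertex in the site model. A closed vertex counts as a singleton cluster. An edge *touches* the clusters of its endpoints. A vertex touches its own cluster and those of its open neighbours. In both models:

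* opening a coordinate merges the clusters it touches, of which there are at most $\Delta+1$;
* an open coordinate touches only one cluster;
* given the states of all coordinates touching the clusters that meet a fixed set, the other coordinates are independent Bernoulli$(p)$.

We use the BK inequality in the following form. For increasing events with finite witnesses,
$$\operatorname{Cov}(1_{\mathcal E},1_{\mathcal E'})\le \mathbb P(\mathcal E\text{ and }\mathcal E'\text{ occur, but not disjointly}). \tag{2}$$

**Large clusters.** For real $t\ge0$, a cluster is *$t$-large* if it has at least $e^t$ vertices. Put
$$\sigma_x^t=1(|K_x|\ge e^t),\qquad \theta_t=\sum_{x\in V_0}\mathbb E\sigma_x^t,\qquad \beta_t=\theta_t-\theta_{t+1},$$
$$\chi_t=\sum_{x\in V_0}\mathbb E\min(|K_x|,e^t)=\theta_0+\int_0^te^s\theta_s\,ds\ \ge\ e^t\theta_t .$$

A *list* $A$ is a finite sequence of vertices, with repetitions allowed, and $|A|$ is its length. Define
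$$X_t(A)=\sum_{a\in A}\sigma_a^t,\qquad q_t(A)=\mathbb P(X_t(A)>0),$$
$$w_t(A)=\mathbb P(A\text{ meets at least two }t\text{-large clusters}),\qquad w_t(A,B)=w_t(A\cup B).$$
The quantity $w_t$ is $\Gamma$-invariant, decreasing in $t$, and increasing in the list. Let $\mathcal J_m(A,B)$ be the event that some cluster which is not $m$-large meets both $A$ and $B$.

**Probes.** A *probe born at $m\ge0$* is a concatenation $A$ of $\lceil1/\theta_m\rceil$ translates of $V_0$ such that
$$\mathbb E X_m(A)^2\le C_0:=14|V_0|^4 .$$
For example, $V_0$ is a probe born at $0$. For $t\ge m$, the second moment method gives
$$q_t(A)\ge c(\theta_t/\theta_m)^2,\qquad \mathbb P\big(X_t(A)>X_{t+1}(A)\big)\ge c(\beta_t/\theta_m)^2. \tag{3}$$

## 3. An approximate Harris inequality

Let $\omega$ be the configuration, and let $\xi$ be independent auxiliary randomness with a $\Gamma$-invariant law. Call $f(\omega,\xi)\in L^2$ *increasing* if it is increasing in $\omega$. Write $\gamma f$ for its translate. For increasing $f,f'$, put
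$$[f,f']=\int_\Gamma \mathbb E\operatorname{Cov}(f,\gamma f'\mid\xi)\,d\gamma\in[0,\infty],\qquad \|f\|=[f,f]^{1/2}.$$

**Lemma 1.**

(i) *We have $[f,f']\le\|f\|\,\|f'\|$. In particular, $\|\cdot\|$ satisfies the triangle inequality.*

(ii) *If $f=X_s(A)$, or if $f$ is a $\{0,1\}$-valued increasing function of $(\sigma_a^s)_{a\in A}$, then $\|f\|\le C|A|(e^s\theta_s)^{1/2}$.*

*Proof.* (i) Let $D_if$ be the value of $f$ with coordinate $i$ open minus its value with $i$ closed. Let $P_z$ be the noise operator that keeps each coordinate of $\omega$ with probability $z$ and resamples it otherwise. Define
$$\Phi_if=\sqrt{p(1-p)}\,P_{\sqrt z}D_if,$$
viewed as an $L^2$ function of $(\omega,\xi,z)$ with $z$ uniform in $[0,1]$. The Fourier–Walsh expansion and the identity $k\int_0^1z^{k-1}dz=1$ give the standard formula
$$\mathbb E\operatorname{Cov}(f,g\mid\xi)=\sum_i\langle\Phi_if,\Phi_ig\rangle\qquad(f,g\in L^2). \tag{4}$$
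If $f$ is increasing, then $\Phi_if\ge0$. The terms of (4) for the pair $(f,\gamma f')$ that lie in the orbit of a coordinate $i$ sum to
$$|\Gamma_i|^{-1}\int\langle\Phi_i(\eta^{-1}f),\Phi_i(\eta^{-1}\gamma f')\rangle\,d\eta .$$
Integrate over $\gamma$, using Tonelli's theorem and unimodularity. With $i$ ranging over orbit representatives, we get
$$[f,f']=\sum_i|\Gamma_i|^{-1}\Big\langle\int\Phi_i(\gamma f)\,d\gamma,\ \int\Phi_i(\gamma f')\,d\gamma\Big\rangle .$$
Now apply Cauchy–Schwarz.

(ii) We use the following fact.

> (P) A finite connected graph with degrees at most $\Delta$ and at least $n$ vertices can be partitioned into connected parts with sizes in $[n,\Delta n]$.

To prove it, take a partition into as many connected parts of size at least $n$ as possible. In a spanning tree of a part, every edge has a side with fewer than $n$ vertices. Direct each edge away from such a side. At a sink, all branches have fewer than $n$ vertices, so the part has at most $\Delta n$ vertices.

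We may assume $s>0$. On $\{\sigma_x^s=1\}$, apply (P) to $K_x$ with $n=\lceil e^s\rceil$. If $\sigma_y^s=1$ and $y$ is outside the part containing $x$, then the two events occur disjointly. By (2),
$$\sum_y\operatorname{Cov}(\sigma_x^s,\sigma_y^s)\le\Delta n\theta_s,$$
so $\|\sigma_x^s\|^2\le Ce^s\theta_s$. The triangle inequality gives the bound for $X_s(A)$. In the second case $X_s(A)-f$ is increasing, so $\|f\|\le\|X_s(A)\|$ by Harris's inequality. ∎

Consider the formal sum over clusters
$$N_t=\sum_K\min(|K|e^{-t},1).$$
Its increments $D_iN_t\le0$ are well defined. Call a function $g(\omega)\in[0,1]$ *$t$-admissible* if $D_ig\ge D_iN_t$ almost surely for every $i$.

The indicator that a given list meets two $t$-large clusters is $t$-admissible. Indeed, it can decrease only when two $t$-large clusters merge, and then $N_t$ drops by at least $1$.

**Lemma 2.** *If $f$ is increasing and $g$ is $t$-admissible, then $\mathbb Ef\,\mathbb Eg\le\mathbb E[fg]+\mathcal N_t(f)$, where*
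$$\mathcal N_t(f):=\int_t^\infty e^{-s}\sum_y\operatorname{Cov}(f,\sigma_y^s)\,ds\ \le\ C\|f\|\,(e^{-t}\theta_t)^{1/2}.$$

*Proof.* Formally, $N_t=\sum_y1/\max(|K_y|,e^t)$, and
$$\frac1{\max(|K_y|,e^t)}=e^{-t}-\int_t^\infty e^{-s}\sigma_y^s\,ds .$$
Changing one coordinate affects only finitely many terms. Therefore
$$D_ig\ge-\sum_y\int_t^\infty e^{-s}D_i\sigma_y^s\,ds .$$
Insert this in (4), using $\Phi_if\ge0$ and the positivity of $P_z$. This gives the first inequality. By Lemma 1, $\sum_y\operatorname{Cov}(f,\sigma_y^s)\le C\|f\|(e^s\theta_t)^{1/2}$ for $s\ge t$. Integrating gives the second. ∎

As a first application, let $f$ indicate that a fixed finite set of coordinates connecting all vertices of $SV_0$ is open. Let $g$ indicate that $SV_0$ meets two $t$-large clusters. Then $fg=0$, $\mathbb Ef\ge c$ and $\|f\|\le C$. Hence
$$w_t(V_0,\gamma V_0)\le Ce^{-t/2}\qquad(\gamma\in S). \tag{5}$$

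**Lemma 3 (chaining).** *For lists $A_0,\dots,A_k$ with $k\ge2$, and for $s\le t$,*
$$w_t(A_0,A_k)\prod_{0<i<k}q_s(A_i)\le\sum_{i=1}^kw_s(A_{i-1},A_i)+Ce^{-(t-s)/2}\,\theta_s\sum_i|A_i| .$$

*Proof.* Let $f$ indicate that each of $A_1,\dots,A_{k-1}$ meets an $s$-large cluster. Let $g$ indicate that $A_0\cup A_k$ meets two $t$-large clusters. If $fg=1$, then some $A_{i-1}\cup A_i$ meets two $s$-large clusters. Bound $\mathbb Ef$ from below by Harris's inequality, and apply Lemmas 1 and 2. ∎

## 4. Local connections

Fix $s\ge0$. Let the *ghost set* $Z$ contain each vertex independently with probability $1-\exp(-e^{-s})$. A set of size $k$ avoids $Z$ with probability $\exp(-ke^{-s})$.

Let $\omega'$ be an independent copy of $\omega$, and take $\xi=(\omega',Z)$. Let $\Lambda$ be the set of coordinates touching no cluster of $\omega'$ that meets $Z$. Define
$$\tilde\omega=\omega\ \text{ on }\Lambda,\qquad \tilde\omega=\omega'\ \text{ off }\Lambda .$$
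The clusters meeting $Z$ are the same in $\tilde\omega$ and in $\omega'$. The pair $(\tilde\omega,Z)$ has the law of $(\omega',Z)$. Given $(\tilde\omega,Z)$, the bits of $\omega$ off $\Lambda$ are independent Bernoulli$(p)$.

A *local cluster* is a cluster of $\tilde\omega$ that avoids $Z$. Each local cluster is connected in $\omega$. For fixed $\xi$, the local clusters partition a fixed set of vertices, and they can only merge as $\omega$ increases. Consequently the following events are increasing, and each implies $A\leftrightarrow B$ in $\omega$.

* $\mathcal E_s^+(A,B)$: some $s$-large local cluster meets both $A$ and $B$.
* $\mathcal E_s(A,B)$: a local cluster meeting $A$ and a local cluster meeting $B$ either coincide, or are touched in $\tilde\omega$ by a common coordinate that is open in $\omega$.

The last alternative matters only for site percolation.

**Lemma 4 (local connection implies uniqueness).** *Let $m\le s\le t$ and $n=|A|+|B|$. For $\mathcal E=\mathcal E_s(A,B)$,*
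$$\mathbb P(\mathcal E)\,w_t(A,B)\le w_m(A)+w_m(B)+\mathbb P(\mathcal J_m(A,B))+C\big(n\theta_t\log(Cne^s)\big)^{1/2}e^{-(t-s)/2}.$$
*For $\mathcal E=\mathcal E_s^+(A,B)$, the same holds without the $\mathcal J_m$ term.*

*Proof.* Suppose $\mathcal E$ occurs and $A\cup B$ meets two $t$-large clusters of $\omega$. Some cluster of $\omega$ meets both lists. If it is $m$-large, then $A$ or $B$ meets two $m$-large clusters. Otherwise $\mathcal J_m$ occurs. For $\mathcal E_s^+$ we can always choose an $m$-large one. By Lemma 2, it remains to prove
$$\|1_{\mathcal E}\|^2\le Cne^s\log(Cne^s).$$

Fix $\xi$. On $\mathcal E$, choose a witness consisting of the open coordinates of the relevant local clusters, together with the common coordinate if there is one. This witness touches at most $\Delta+1$ local clusters. If the translated event $\gamma\mathcal E$ occurs and $\gamma(A\cup B)$ meets none of these clusters, then the two events occur disjointly.

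By (2), $\|1_{\mathcal E}\|^2\le Cn\,\mathbb EY$. Here $Y$ is the largest size of a local cluster that meets $A\cup B$ or shares a touching coordinate with a local cluster meeting $A\cup B$.

A cluster $K$ shares touching coordinates with at most $C|K|$ others. Condition on $\tilde\omega$, average over $Z$, and use $|K|\exp(-|K|e^{-s})\le e^s$. This gives $\mathbb P(Y\ge ke^s)\le Cne^se^{-k}$, and hence $\mathbb EY\le Ce^s\log(Cne^s)$. ∎

The next lemma is an averaged version. It produces widely spread translates of a probe that are unlikely to meet a large cluster different from the one the probe meets.

**Lemma 5 (spreading).** *Let $A$ be a probe born at or before $m$. Suppose $e^s\ge4\Delta e^m$, $\beta_s>0$ and $t\ge s$. There is a probability measure $\nu$ on $\Gamma$, with density at most $C\theta_m^2/(e^s\beta_s)$, such that for $\nu$-almost every $\eta$,*
$$w_t(A,\eta A)\le\frac C{\beta_s}\Big(\frac{w_m(A)^{1/2}}{|A|}+\theta_me^{-(t-s)/2}\Big).$$

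*Proof.* Put $n=\lfloor e^s/(2\Delta)\rfloor\ge\max(2,e^m)$. Call a pair $(x,y)$ *separated* if $x,y$ lie in the same local cluster and belong to vertex-disjoint connected subgraphs of it, each with at least $n$ vertices. This event is increasing and symmetric in $x,y$. By BK, its probability is at most $\theta_m^2$. Define
$$f_\eta=\sum_{a,b\in A}1\big((a,\eta b)\text{ is separated}\big),\qquad F=\int f_\eta\,d\eta .$$
The list $A$ has equally many entries in each orbit. Hence $F=\sum_{a\in A}F_a$, where
$$F_a=\frac{|A|}{|V_0|}\sum_y|\Gamma_y|\,1\big((a,y)\text{ is separated}\big).$$
We need three estimates. In them, $K_a$ is the cluster in $\tilde\omega$.

First, suppose $e^s\le|K_a|<e^{s+1}$. Then $K_a$ avoids $Z$ with probability at least $e^{-e}$. If it does, (P) shows that at least half of its vertices form a separated pair with $a$. So
$$\mathbb EF\ge c|A|^2e^s\beta_s .$$

Second, $\mathbb E\big[|K_a||K_b|1(K_a,K_b\text{ avoid }Z)\mid\tilde\omega\big]\le Ce^{2s}$. So
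$$\mathbb EF^2\le C|A|^2e^{2s}\,\mathbb EX_m(A)^2\le C|A|^2e^{2s}.$$

Third, separated pairs in different local clusters have disjoint witnesses. By (2),
$$\|F_a\|^2\le C|A|^2\,\mathbb E\big[|K_a|^3;\ |K_a|\ge n,\ K_a\cap Z=\emptyset\big]\le C|A|^2e^{3s}\theta_m .$$
Thus $\|F\|\le C|A|^2(e^{3s}\theta_m)^{1/2}$.

Let $g_\eta$ indicate that $A\cup\eta A$ meets two $t$-large clusters of $\omega$. If $f_\eta g_\eta>0$, then $A$ or $\eta A$ meets two $m$-large clusters. The substitution $\eta\mapsto\eta^{-1}$ exchanges these two cases. Cauchy–Schwarz therefore gives
$$\int\mathbb E[f_\eta g_\eta]\,d\eta\le2\big(w_m(A)\,\mathbb EF^2\big)^{1/2}.$$
Apply Lemma 2 to $f_\eta,g_\eta$ and integrate. Since $\mathcal N_t$ is linear,
$$\int\mathbb Ef_\eta\;w_t(A,\eta A)\,d\eta\le C|A|e^sw_m(A)^{1/2}+C|A|^2e^s\theta_me^{-(t-s)/2}.$$
Take the probability measure with density $\mathbb Ef_\eta/\mathbb EF\le C\theta_m^2/(e^s\beta_s)$. Condition it on $w_t(A,\eta A)$ being at most twice its mean. This at most doubles the density, and the result is the required $\nu$. ∎

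**Lemma 6 (uniqueness implies local connection).** *For $m\le s$,*
$$\mathbb P(\mathcal E_s^+(A,B))\ge e^{-e}q_m(B)\,\mathbb P\big(X_s(A)>X_{s+1}(A)\big)-w_m(A,B)-C|B|\theta_me^{-(s-m)/2}.$$

*Proof.* Let $g$ be the maximum of $\exp(-|K|e^{-s})$ over the $s$-large clusters $K$ meeting $A$, with $g=0$ if there are none. Suppose a maximizing cluster merges with other clusters of total size $k$. Then $g$ drops by at most $\min(ke^{-s},1)$, and $N_s$ drops by at least this amount. So $g$ is $s$-admissible. Also $\mathbb Eg\ge e^{-e}\,\mathbb P(X_s(A)>X_{s+1}(A))$.

Let $f=1(X_m(B)>0)$. Suppose $fg>0$ and $A\cup B$ meets only one $m$-large cluster. That cluster is $s$-large, meets both lists, and avoids an independent ghost set with probability $g$. Since $(\omega,Z)$ and $(\tilde\omega,Z)$ have the same law,
$$\mathbb E[fg]\le\mathbb P(\mathcal E_s^+(A,B))+w_m(A,B).$$
Now apply Lemmas 1 and 2. ∎

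**Lemma 7 (correlation implies local connection).**
$$\mathbb E\operatorname{Cov}\big(1_{A\leftrightarrow Z},1_{B\leftrightarrow Z}\mid Z\big)\le C\,\mathbb P(\mathcal E_s(A,B))^{1/4}.$$

*Proof.* By Jensen's inequality, we may fix $Z$. Work in the configuration $\tilde\omega$, and put
$$\pi=\mathbb P(\mathcal E_s(A,B)),\quad U_A=\{A\not\leftrightarrow Z\},\quad U_B=\{B\not\leftrightarrow Z\},\quad H=U_A\cap\{A\not\leftrightarrow B\}.$$
Since $\mathbb P(U_A\cap U_B\cap\{A\leftrightarrow B\})\le\pi$, the covariance is at most
$$\pi+\mathbb P(H\cap U_B)-\mathbb P(H)\mathbb P(U_B). \tag{6}$$

Explore the clusters of $B$ by querying, one at a time, coordinates $i_1,i_2,\dots$ that touch the parts found so far. Let $(\mathcal F_k)$ be the resulting filtration and $M_k=\mathbb P(U_B\mid\mathcal F_k)$. Then
$$M_k-M_{k-1}=-d_k(\tilde\omega(i_k)-p),\qquad p(1-p)\,\mathbb E\sum_kd_k^2\le1,$$
where $d_k\in[0,1]$ is $\mathcal F_{k-1}$-measurable.

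Let $\mathcal A$ be generated by the exploration of the clusters of $A$, so that $H\in\mathcal A$. Call a query *blocked* if it touches one of these clusters. Let $\kappa_k$ be the sum of $d_l$ over blocked queries with $l\le k$.

On $H$, blocked queries are closed and the other queries are fresh. Thus, on $H$, the process $M_k-p\kappa_k$ is a martingale for $\mathcal A\vee\mathcal F_k$. By monotonicity, we also have $\mathbb P(U_B\mid\mathcal A\vee\mathcal F_k)\ge M_k$ on $H$.

Fix $\lambda\in(0,1]$. Let $\tau$ be the first time at which $M_k\le\lambda$, or $\kappa_k\ge1$, or the exploration ends. Then $\kappa_\tau\le2$, and
$$\mathbb E[M_\tau;H]=\mathbb P(H)\mathbb P(U_B)+p\,\mathbb E[\kappa_\tau;H],\qquad \mathbb E[\kappa_\tau;H\cap U_B]\ge\lambda\,\mathbb E[\kappa_\tau;H].$$
The first is optional stopping. The second follows by conditioning just before each blocked query, since $M_{k-1}>\lambda$ for $k\le\tau$.

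On $U_B$ we have $M_\tau=1$, or $\kappa_\tau\ge1$, or $\min_kM_k\le\lambda$. Moreover, $\mathbb P(U_B,\ \min_kM_k\le\lambda)\le\lambda$. Hence
$$\mathbb P(H\cap U_B)-\mathbb P(H)\mathbb P(U_B)\le\lambda+2\lambda^{-1}\,\mathbb E[\kappa_\tau;H\cap U_B]. \tag{7}$$

It remains to bound the last expectation. Suppose $H\cap U_B$ occurs and some blocked query lies outside $\Lambda$. With conditional probability $p$, that coordinate is open in $\omega$, and then $\mathcal E_s(A,B)$ occurs. This case therefore contributes at most $2\pi/p$.

On $H\cap U_B$, every blocked query in $\Lambda$ is closed and pivotal for $A\leftrightarrow B$. Let $\mathcal Z$ be generated by the exploration of the clusters meeting $Z$, so that $U_A\cap U_B\in\mathcal Z$. Put
$$\alpha_k=1_{U_A\cap U_B}\,1(i_k\in\Lambda)\;\mathbb P(i_k\text{ is pivotal for }A\leftrightarrow B\mid\mathcal Z\vee\mathcal F_{k-1}).$$
The martingale $\mathbb P(U_A\cap U_B\cap\{A\leftrightarrow B\}\mid\mathcal Z\vee\mathcal F_k)$ has increments $\alpha_k(\tilde\omega(i_k)-p)$. So $p(1-p)\,\mathbb E\sum_k\alpha_k^2\le\pi$. By Cauchy–Schwarz, the blocked queries in $\Lambda$ contribute at most
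$$(1-p)\,\mathbb E\sum_kd_k\alpha_k\le\sqrt\pi/p .$$
Thus $\mathbb E[\kappa_\tau;H\cap U_B]\le3\sqrt\pi/p$. Combine (6) and (7) with $\lambda=\pi^{1/4}$, or let $\lambda\downarrow0$ if $\pi=0$. ∎

## 5. The extremal scale and flat intervals

Put $Q=50^3$. Lemma 9 will provide an absolute constant $\varepsilon$. We then choose an absolute $\delta\in(0,1/4)$, sufficiently small in terms of $Q$ and $\varepsilon$.

Since $\mathbb E_p|K_x|<\infty$, the function $e^{\delta t}\theta_t$ tends to zero. It is upper semicontinuous, so it attains its maximum at some $T\ge0$. We will show that $T\le T_0(G)$, uniformly in $p$.

**From now on, assume that $T$ is larger than a sufficiently large constant depending only on $G$.** We seek a contradiction.

Put $T'=(1+10/\delta)T$. By maximality,
$$\theta_T\ge e^{-\delta T}\theta_0,\qquad \theta_{T'}\le e^{-10T}\theta_T. \tag{8}$$
Let $R$ be the least integer with $|S^R|\ge e^{T'+10T}$. By (1),
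$$\log R\le CT^{1/3}. \tag{9}$$
This is the only use of the growth hypothesis.

**Lemma 8.** *There is no list $A$ and time $t\le T$ such that $|A|\theta_t\le e^T$, $q_t(A)\ge e^{-T}$, and $w_t(A,\gamma A)\le q_t(A)^2/2$ for all $\gamma\in S^R$.*

*Proof.* Harris's inequality would give $\mathbb P(A\leftrightarrow\gamma A)\ge e^{-2T}/2$ for all $\gamma\in S^R$. We have $|A|\le e^{2T}$ by (8). Splitting according to whether $A$ meets a $T'$-large cluster gives
$$\frac1{|S^R|}\int_{S^R}\mathbb P(A\leftrightarrow\gamma A)\,d\gamma\le|A|\theta_{T'}+\frac{C|A|^2e^{T'}}{|S^R|}\le e^{-9T}+Ce^{-6T}.$$
This is a contradiction. ∎

Call an interval $[t,t+h]$ *flat* if $\theta_t-\theta_{t+h}\le e^{-h}\theta_t$.

Once a parameter $L$ has been specified, $x\lesssim y$ means $x\le e^{O(L)}y$. We will always have $L\ge cT^{2/5}$, so this notation absorbs graph constants and fixed powers of $T$.

**Lemma 9.** *There is an absolute $\varepsilon>0$ with the following property. Let $0\le m\le t<t+h\le T$ and $h\ge Q^{-3}T^{2/5}$. Suppose a list $A$ and a probability measure $\nu$ on $\Gamma$ satisfy:*

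(a) *$|A|\chi_t\le e^{t+\varepsilon h}$ and $q_t(A)\ge e^{-\varepsilon h}$;*

(b) *$w_m(A)\le e^{-h}$, and $w_t(A,\gamma A)\le e^{-h}$ both for all $\gamma\in S$ and for $\nu$-almost every $\gamma$;*

(c) *$\int\mathbb P(\mathcal J_m(A,\gamma\eta A))\,d\nu(\eta)\le e^{-h}$ for every $\gamma\in\Gamma$.*

*Then $[t,t+h]$ is not flat.*

*Proof.* Suppose it is flat. Take $L=\varepsilon h$ and $q=q_t(A)$. By (a), $|A|\theta_t\lesssim1$, so
$$\mathbb P\big(A\text{ meets a cluster with size in }[e^t,e^{t+h})\big)\lesssim e^{-h}. \tag{10}$$
For translates $A_i$ of $A$, write
$$\sigma_i=1(X_t(A_i)>0),\qquad c_{ij}=\operatorname{Cov}(\sigma_i,\sigma_j),\qquad w_{ij}=w_t(A_i,A_j)=\mathbb Eg_{ij},$$
where $g_{ij}$ indicates that $A_i\cup A_j$ meets two $t$-large clusters.

*Step 1: two triangle inequalities.* Lemma 2 at time $t+h$, together with (10), gives
$$q\,w_{13}\le\mathbb E[\sigma_2g_{13}]+e^{O(L)-h/2}.$$
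Since $\sigma_2g_{13}\le g_{12}+g_{23}$,
$$w_{13}\lesssim w_{12}+w_{23}+e^{-h/2}. \tag{11}$$

For a sharper bound, let $k_{ij}$ indicate that some $t$-large cluster meets both $A_i$ and $A_j$. Put $g'_{ij}=\sigma_i\sigma_j-k_{ij}\le g_{ij}$. Then
$$\sigma_2g_{13}\le g'_{12}\sigma_3+g'_{23}\sigma_1+g_{11}+g_{22}+g_{33}.$$
The functions $k_{12}$ and $\sigma_1+\sigma_2-\sigma_1\sigma_2$ are increasing. Harris's inequality therefore gives $\mathbb E[g'_{12}\sigma_3]\le q\,w_{12}+c_{13}+c_{23}$, and similarly for the second term. Dividing by $q$,
$$w_{13}\le w_{12}+w_{23}+e^{O(L)}\big(c_{12}+c_{13}+c_{23}+e^{-h/2}\big). \tag{12}$$
The coefficients of $w_{12}$ and $w_{23}$ here are exactly $1$, so (12) can be iterated many times.

*Step 2: correlated pairs.* Use ghosts with $s=t+h/2$. By (10),
$$\mathbb P(\sigma_i\ne1_{A_i\leftrightarrow Z})\le e^{O(L)-h}+\exp(-e^{h/2})+|A|\chi_te^{-s}\lesssim e^{-h/2}.$$
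If $c_{ij}\ge e^{-h/50}$ and $\varepsilon$ is small, Lemma 7 gives $\mathbb P(\mathcal E_s(A_i,A_j))\gtrsim e^{-2h/25}$.

Apply Lemma 4 at time $t+h$. Its last term is $\lesssim e^{-h/4}$, because $|A|\le e^{2T}$. Using (10) again, we obtain
$$c_{ij}\ge e^{-h/50}\ \text{ and }\ \mathbb P(\mathcal J_m(A_i,A_j))\le e^{-h/4}\quad\Longrightarrow\quad w_{ij}\lesssim e^{-h/6}. \tag{13}$$

*Step 3: a long chain.* By (9), $R\le e^{h/100}$. Fix $\gamma\in S^R$, and choose $\mathrm{id}=\gamma_0,\dots,\gamma_R=\gamma$ with $\gamma_i^{-1}\gamma_{i+1}\in S$.

Sample $\eta_0,\dots,\eta_R$ independently from $\nu$ and put $A_i=\gamma_i\eta_iA$. By (b) and (c), we can fix an outcome with $w_t(A,\eta_iA)\le e^{-h}$ for all $i$ and
$$\mathbb P(\mathcal J_m(A_i,A_j))\le(R+1)^2e^{-h}\le e^{-h/4}\qquad(i\ne j).$$
Apply (11) twice along $A_i,\gamma_iA,\gamma_{i+1}A,A_{i+1}$. This gives $w_{i,i+1}\lesssim e^{-h/2}$.

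Set $i_0=0$. Given $i_k$, let $j_k$ be the largest $j\in[i_k,R]$ such that $j=i_k$ or $c_{i_kj}\ge e^{-h/50}$. Stop if $j_k=R$, and otherwise put $i_{k+1}=j_k+1$.

By (13) and (11), both $w_{i_kj_k}$ and $w_{i_ki_{k+1}}$ are $\lesssim e^{-h/6}$. Any two distinct indices among the $i_k$ have covariance less than $e^{-h/50}$. Applying (12) to the triples $(i_0,i_k,i_{k+1})$ and summing gives
$$w_{i_0i_k}\lesssim Re^{-h/50}\le e^{-h/100}\qquad\text{for every }k.$$
For the final $k$, apply (11) three times along $A,A_0,A_{i_k},A_R,\gamma A$. We obtain $w_t(A,\gamma A)\lesssim e^{-h/100}$. For small $\varepsilon$ this is at most $q^2/2$, which contradicts Lemma 8. ∎

## 6. The multiscale induction

The function $-\log\theta_t$ is nondecreasing, and by (8) it increases by at most $\delta T$ on $[0,T]$. Call $t\in[0,T]$ *good* if
$$|\log\theta_{t'}-\log\theta_t|\le\sqrt\delta\,|t'-t|\qquad\text{for all }t'\in[0,T].$$
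By the Vitali covering lemma, the times that are not good have measure at most $5\sqrt\delta\,T$. Let $\rho(I)$ be the proportion of good times in an interval $I$.

Choose $\ell_0\in[T^{2/5},QT^{2/5})$ and an integer $J$ with $Q^J\ell_0=T/6$.

**Proposition 10.** *Let $0\le j\le J$ and $\ell=Q^j\ell_0$. Put $I=[t_0,t_0+\ell)$ and $I^*=[t_0-\ell,t_0+2\ell]$. Suppose that $I^*\subseteq[0,T]$, that $\rho(I)>0$, and that $I^*$ contains no flat interval of length $\ell/Q^3$. Let $A$ be a probe born in $[t_0-21\ell,t_0-\ell]$, and let $r\ge1$ be an integer such that*
$$w_{t_0-\ell}(A,\gamma A)\le e^{-\ell}\qquad(\gamma\in S^r).$$
*Then, with $n=\lceil Q^{2j/3}\rho(I)\rceil$,*
$$w_{t_0+2\ell}(A,\gamma A)\le e^{-2\ell/Q}\qquad(\gamma\in S^{2^nr}).$$

*Proof.* Put
$$L=\sqrt\delta\,\ell,\qquad u=\ell/Q,\qquad h=\ell/Q^3 .$$
The implicit constants below do not depend on $j$. We choose $\delta$ so that each term $O(L)$ in this proof is at most $\varepsilon\ell/Q^4$.

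Since $I$ contains a good time, the values of $\theta$ between the birth of $A$ and $t_0+2\ell$ are within a factor $e^{O(L)}$ of one another. For the same reason, $\theta_s\lesssim e^{\sqrt\delta(t-s)}\theta_t$ whenever $s\le t\in I^*$. Together with (3), this gives
$$1\lesssim|A|\theta_t\lesssim1,\qquad q_t(A)\gtrsim1,\qquad \chi_t\lesssim e^t\theta_t\qquad(t\in I^*). \tag{14}$$
The same bounds hold for any probe born in $I^*$, at all later times in $I^*$. Also $w_t(A)\le e^{-\ell}$ throughout $I^*$.

If $j=0$, then $n=1$. For $\gamma_1,\gamma_2\in S^r$, Lemma 3 applied to $A,\gamma_1A,\gamma_1\gamma_2A$ gives $w_{t_0+2\ell}(A,\gamma_1\gamma_2A)\lesssim e^{-\ell}$, which suffices.

Now let $j\ge1$. Every subinterval of $I^*$ of length $h$ is non-flat. By the pigeonhole principle, it contains a time $s$ with
$$\beta_s\ge e^{-2h}\theta_s. \tag{15}$$
Let $\mathcal U(t,r')$ be the statement that $w_t(A,\gamma A)\le e^{-2u}$ for all $\gamma\in S^{r'}$. It persists as $t$ increases, and $\mathcal U(t_0-\ell,r)$ holds.

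**Claim.** *Let $I'=[t_1,t_1+u)\subseteq I$ have $\rho(I')>0$, and put $n'=\lceil Q^{2(j-1)/3}\rho(I')\rceil$. For every integer $r'\ge1$,*
$$\mathcal U(t_1-21u,r')\quad\Longrightarrow\quad\mathcal U(t_1+20u,2^{n'}r').$$

To prove the claim, put $m=t_1-21u$. All times used below lie in $I^*$.

*Step 1: spread the probe.* Choose $s\in[m+u,m+2u]$ satisfying (15). Lemma 5 with $t=m+10u$ gives a measure $\nu$ whose density satisfies
$$\|\nu\|_\infty\lesssim e^{2h-u}e^{-m}\theta_m. \tag{16}$$
It also gives $w_{m+10u}(A,\eta A)\lesssim e^{2h}(e^{-\ell/2}+e^{-4u})$. Hence
$$w_{m+10u}(A,\eta A)\le e^{-3u}\qquad\text{for }\nu\text{-almost every }\eta. \tag{17}$$

*Step 2: exclude shorter flat intervals.* For every $\gamma\in\Gamma$, (14) and (16) give
$$\int\mathbb P(\mathcal J_m(A,\gamma\eta A))\,d\nu(\eta)\le C\|\nu\|_\infty|A|^2\chi_m\lesssim e^{2h-u}.$$
Apply Lemma 9 to $A,\nu,m$ and intervals of length $u/Q^3$. The display gives (c), and (14) gives (a). Condition (b) follows from $\mathcal U(m,r')$ and (17). So $[t_1-u,t_1+2u]$ contains no flat interval of length $u/Q^3$.

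*Step 3: build a new probe.* Let $k=\lceil C_0/(|A|\theta_m)^2\rceil\lesssim1$. Sample $\eta_1,\dots,\eta_k$ independently from $\nu$, and let $B$ be the concatenation of the lists $\eta_iA$.

Given the $\eta_i$, the variable $Y=X_m(B)/|B|$ has mean $\theta_m/|V_0|$. Separate the diagonal and off-diagonal terms in its variance. By Lemma 1(ii) and (16), the variance averaged over the $\eta_i$ is at most
$$\frac{C_0}{k|A|^2}+\frac{\|\nu\|_\infty\|X_m(A)\|^2}{|A|^2}\le\theta_m^2+e^{O(L)+2h-u}\theta_m^2\le2\theta_m^2 .$$
Fix $\eta_1,\dots,\eta_k$ for which this variance bound and (17) hold.

The list $B$ consists of blocks, each a translate of $V_0$. Choose $\lambda=\lceil1/\theta_m\rceil$ blocks independently and uniformly, and concatenate them to form $A'$. Note that $\lambda\theta_m\le2|V_0|$. Averaged over this choice,
$$\mathbb EX_m(A')^2\le\lambda|V_0|\theta_m+\lambda^2|V_0|^2\,\mathbb EY^2\le14|V_0|^4 .$$
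So some choice of $A'$ is a probe born at $m$, with all its entries in $\bigcup_i\eta_iA$.

*Step 4: apply the induction hypothesis.* For $\gamma\in S^{r'}$, including $\gamma=\mathrm{id}$, apply Lemma 3 to the chains
$$\eta_iA,\quad A,\quad \gamma A,\quad \gamma\eta_{i'}A$$
between the times $m+10u$ and $m+20u=t_1-u$. The links are bounded by (17) and $\mathcal U(m,r')$. A union bound over pairs of translates gives
$$w_{t_1-u}(A',\gamma A')\le e^{O(L)}k^2e^{-2u}\le e^{-u}.$$
By Step 2, the induction hypothesis applies to $A'$ and $I'$. Thus
$$w_{t_1+2u}(A',\gamma A')\le e^{-2u/Q}\qquad(\gamma\in S^{2^{n'}r'}). \tag{18}$$

*Step 5: return to the old probe.* Fix $\gamma\in S^{2^{n'}r'}$, and choose $s'\in[t_1+3u,t_1+4u]$ satisfying (15). Apply Lemma 6 with times $t_1+2u$ and $s'$. By (3), (14) and (18),
$$\mathbb P(\mathcal E_{s'}^+(A',\gamma A'))\ge e^{-O(L)-4h}-e^{-2u/Q}-e^{O(L)-u/2}\gtrsim e^{-4h},$$
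where we used $h=u/Q^2$. Since $k\lesssim1$, there are $i,i'$ with
$$\mathbb P(\mathcal E_{s'}^+(\eta_iA,\gamma\eta_{i'}A))\gtrsim e^{-4h}.$$
Lemma 4 and the bound $w_m(A)\le e^{-\ell}$ now give
$$w_{t_1+12u}(\eta_iA,\gamma\eta_{i'}A)\le e^{O(L)+4h}\big(e^{-\ell}+e^{-4u}\big)\le e^{-3u}.$$
Finally, apply Lemma 3 to $A,\eta_iA,\gamma\eta_{i'}A,\gamma A$ between the times $t_1+12u$ and $t_1+20u$. The two outer links are bounded by (17). We obtain
$$w_{t_1+20u}(A,\gamma A)\le e^{O(L)-3u}\le e^{-2u}.$$
This proves the claim.

To finish, divide $I$ into $Q$ consecutive intervals of length $u$. Their values of $\rho$ sum to $Q\rho(I)$. For some residue class of indices modulo $50$, the sum is therefore at least $Q\rho(I)/50=Q^{2/3}\rho(I)$.

Apply the claim successively to the intervals of this class that have $\rho>0$. This is possible because each application uses a time window of length $41u<50u$. The resulting integers $n'$ sum to at least $n$, and the last window ends before $t_0+2\ell$. Hence $\mathcal U(t_0+2\ell,2^nr)$ holds. ∎

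## 7. Proofs of the main results

*Proof of the Theorem.* We apply Proposition 10 with
$$j=J,\qquad \ell=T/6,\qquad t_0=4\ell,\qquad A=V_0,\qquad r=1 .$$
Here $I^*=[T/2,T]$ and $\rho(I)\ge1-30\sqrt\delta\ge1/2$. By (5),
$$w_{3\ell}(V_0,\gamma V_0)\le Ce^{-3\ell/2}\le e^{-\ell}\qquad(\gamma\in S).$$

It remains to check that no interval $[t,t+h]\subseteq I^*$ with $h=\ell/Q^3$ is flat. By (8), some $x\in V_0$ has $\mathbb E\sigma_x^t\ge e^{-\delta T}$. Use Lemma 9 with the one-entry list $(x)$, with $m=0$, and with $\nu$ the point mass at the identity.

* Condition (a) holds because $\chi_t\le|V_0|e^t$ and $\delta T\le\varepsilon h$.
* Condition (b) follows from (5) and the fact that one vertex meets only one cluster.
* Condition (c) holds because every cluster is $0$-large.

So Proposition 10 applies, with $n\ge\frac12(\ell/\ell_0)^{2/3}\ge cT^{2/5}$. By (9), $2^n\ge R$. Therefore, for all $\gamma\in S^R$,
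$$w_T(V_0,\gamma V_0)\le e^{-T/(3Q)}\le\tfrac12e^{-2\delta T}\le\tfrac12q_T(V_0)^2 .$$
This contradicts Lemma 8.

Thus $T\le T_0(G)$ for every $p\in[1/(2\Delta),p_c)$. By the definition of $T$,
$$\theta_t\le|V_0|\,e^{\delta T_0}e^{-\delta t}\qquad(t\ge0).$$
This range of $p$ is nonempty, since $p_c\ge1/(\Delta-1)$. The event $\{|K_v|\ge n\}$ depends on finitely many coordinates, so the bound extends to $p_c$ by continuity. It extends to smaller $p$ by monotonicity. ∎

*Proof of the Corollary.* Letting $n\to\infty$ in the Theorem shows that there is no infinite cluster at $p_c$. In particular, $0<p_c<1$.

The event $\{|K_v|\ge n\}$ is decided by at most $(\Delta+1)n$ adaptive queries. The laws of that many independent bits at parameters $p$ and $p_c$ are at total variation distance at most $C\sqrt n\,(p-p_c)$. Hence
$$\mathbb P_p(|K_v|=\infty)\le Cn^{-\delta}+C\sqrt n\,(p-p_c).$$
Take $n=\lceil(p-p_c)^{-1}\rceil$. ∎

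## References

[AKN] M. Aizenman, H. Kesten and C. M. Newman, *Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation*, Comm. Math. Phys. 111 (1987).

[AV] T. Antunović and I. Veselić, *Sharpness of the phase transition and exponential decay of the subcritical cluster size for percolation on quasi-transitive graphs*, J. Stat. Phys. 130 (2008).

[BL] A. Bou-Rabee and J. Leder, *Percolation after Anthropic: Lean 4 proofs of the Kozma–Nitzan connection inequalities and of site percolation at criticality*, Lean formalization repository (2026).

[BS] I. Benjamini and O. Schramm, *Percolation beyond $\mathbb Z^d$, many questions and a few answers*, Electron. Comm. Probab. 1 (1996).

[C] R. Cerf, *A lower bound on the two-arms exponent for critical percolation on the lattice*, Ann. Probab. 43 (2015).

[EH] P. Easo and T. Hutchcroft, *The critical percolation probability is local*, preprint (2023).

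[Gl] N. Gladkov, *Percolation inequalities and decision trees*, arXiv:2408.08457.

[Go] J.-B. Gouéré, *On the proof of the Kozma–Nitzan conjecture*, arXiv:2610.30063.

[HH] J. Hermon and T. Hutchcroft, *No percolation at criticality on certain groups of intermediate growth*, arXiv:1809.11112.

[H1] T. Hutchcroft, *Critical percolation on any quasi-transitive graph of exponential growth has no infinite clusters*, C. R. Math. 354 (2016).

[H2] T. Hutchcroft, *Locality of the critical probability for transitive graphs of exponential growth*, arXiv:1808.08940.

[H3] T. Hutchcroft, *Nonuniqueness and mean-field criticality for percolation on nonunimodular transitive graphs*, J. Amer. Math. Soc. 33 (2020).

[H4] T. Hutchcroft, *Power-law bounds for critical long-range percolation below the upper-critical dimension*, Probab. Theory Related Fields 181 (2021).

[KN] G. Kozma and S. Nitzan, *A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality*, preprint (2024).

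[O1] OpenAI, *No percolation at criticality on quasi-transitive graphs*, preprint, 24 September 2026, github.com/openai/math.

[O2] OpenAI, *Nonuniqueness of percolation on nonamenable quasi-transitive graphs*, preprint, 24 September 2026, github.com/openai/math.
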